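# Group algebras of higher rank lattices and reconstruction of von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be an irreducible lattice in a centre-free semisimple Lie group whose simple factors have real rank at least two, and let $H$ be any group. We prove that every algebra isomorphism $\mathbb CH\to\mathbb C\Gamma$ is similar, by an affiliated operator, to a $*$-isomorphism of group von Neumann algebras. No compatibility with involutions, traces or norms is assumed.

This reduces the isomorphism problem for the group algebras of these lattices, in characteristic zero, to $W^*$-superrigidity. By a separate argument, we show that the torsion-free principal congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, are determined among all groups by their integral group rings.

## 1. Introduction

A group algebra does not come with its basis. Once the basis is lost, so are the involution $g\mapsto g^{-1}$, the trace and the $\ell^2$-norm, from which the von Neumann algebra $L\Gamma$ is built.

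There are therefore two rigidity problems for a group $\Gamma$. The isomorphism problem, which goes back to Higman, asks whether the group ring determines $\Gamma$. Connes' problem asks whether $L\Gamma$ does. Between them lies the question whether the abstract algebra $\mathbb C\Gamma$ determines $L\Gamma$. We answer it for all higher rank lattices (Definition 2.1), cocompact or not, with or without torsion.

**Theorem.** *Let $\Gamma$ be a higher rank lattice, $H$ a group, and $\varphi:\mathbb CH\to\mathbb C\Gamma$ an isomorphism of $\mathbb C$-algebras. Then there are a $*$-isomorphism $\Psi:LH\to L\Gamma$ and an invertible operator $a$ affiliated with $L\Gamma$ such that $\varphi(x)=a\Psi(x)a^{-1}$ for all $x\in\mathbb CH$.*

This is Theorem 7.1. Three remarks may help to place it.

First, the analytic invariants of $\Gamma$ become invariants of a ring. The canonical trace is intrinsic, and the unknown group $H$ has property (T).

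Second, $W^*$-superrigidity of $\Gamma$ now implies that $k\Gamma$ determines $\Gamma$, for every field $k$ of characteristic zero (Corollary 7.4). Connes and Khalkhali [11] report a recent classification of the finite index bimodules between factors of property (T) lattices and arbitrary ICC group factors. Granting $W^*$-superrigidity, which concerns the case of invertible bimodules, the isomorphism problem is thus solved for all higher rank lattices. We have not checked that work, so we keep $W^*$-superrigidity as an explicit hypothesis in 7.4. Nothing else here depends on it.

Third, over $\mathbb Z$ one can sometimes do without this hypothesis. Theorem 8.1 shows that the principal congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$, for $n\ge3$ and level at least $3$, are determined by their integral group rings.

For finite groups, the integral isomorphism problem has a positive answer in the nilpotent case (Roggenkamp and Scott [20]) and a negative one in general (Hertweck [13]). For torsion-free groups, the classical method is to show that all units are trivial [14], as happens for left-orderable groups. But subgroups of finite index in $\mathrm{SL}_n(\mathbb Z)$, $n\ge 3$, are not left-orderable [22]. Moreover, torsion-free groups can have non-trivial units, over fields [12] and even over $\mathbb Z$ (see [2]). On the analytic side, the first $W^*$-superrigid groups are due to Ioana, Popa and Vaes [15], and property (T) alone does not imply $W^*$-superrigidity [23]. Such results concern isomorphisms that respect the involution. We know of no earlier result on arbitrary isomorphisms of group algebras of higher rank lattices.

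Section 2 states the main theorems we quote. Part I (Sections 3 to 5) finds a tower of finite quotients of $H$ in whose group algebras $\Gamma$ also has finite image. The tool is a Casimir operator, which belongs to the centre of the category of finite dimensional $\Gamma$-modules. Seen from $H$, it is an invariant distribution on a $p$-adic Lie group, and a local argument shows that it vanishes away from the identity.

Part II (Sections 6 to 9) compares the two unitary structures on this tower. Property (T) keeps them at bounded distance in measure, and the Theorem follows in the limit. We then treat congruence subgroups and close with some comments.

**Contents**

1. Introduction
2. Preliminaries on lattices and affiliated operators

Part I. Representations with finite image

3. The Casimir operator
4. A $p$-adic quotient
5. The support of the Casimir operator

Part II. Reconstruction

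6. Comparing two unitary structures
7. The main result
8. Congruence subgroups
9. Comments

## 2. Preliminaries on lattices and affiliated operators

*2.1. Definition.* A *higher rank lattice* is an irreducible lattice in a non-trivial connected semisimple real Lie group with trivial centre, all of whose simple factors have real rank at least two.

Until the end of Section 7, $\Gamma$ is such a lattice. It is finitely generated and has property (T). We fix a finite set $S\subset\Gamma$ and $\kappa>0$ such that, for every vector $\xi$ of every unitary representation $\mathcal H$,
$$\max_{g\in S}\|g\xi-\xi\|\ \ge\ \kappa\cdot\operatorname{dist}(\xi,\mathcal H^\Gamma).$$

**2.2. Theorem** (Margulis [18, Chapters VIII and IX]). *There are a connected adjoint semisimple $\mathbb Q$-group $\mathbf G$ and a Zariski dense embedding $\Gamma\subset\mathbf G(\mathbb Q)$, commensurable with $\mathbf G(\mathbb Z)$, with the following property. A subgroup of finite index of $\Gamma$ lifts to $\widetilde{\mathbf G}(\mathbb Q)$, where $\widetilde{\mathbf G}$ is the simply connected cover, and every representation $\rho:\Gamma\to\mathrm{GL}_n(\mathbb C)$ agrees on a further subgroup of finite index with an algebraic representation $\tilde\rho$ of $\widetilde{\mathbf G}$.*

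The same holds over $\mathbb Q_p$. Indeed, $\mathbb Q_p$ embeds in $\mathbb C$, and $\tilde\rho$ is defined over $\mathbb Q_p$ by Zariski density. In particular, all finite dimensional $\mathbb Q_p\Gamma$-modules are semisimple.

**2.3. Theorem** (Peterson; see Boutonnet and Houdayer [7, Theorem C], and Bekka [4] for $\mathrm{SL}_n(\mathbb Z)$). *Let $N$ be a finite factor with trace $\tau$, generated by a unitary representation $u:\Gamma\to N$. Then either $N$ is finite dimensional, or $\tau(u(g))=0$ for all $g\ne1$.*

In the second case $u$ identifies $L\Gamma$ with $N$.

*2.4. Affiliated operators.* Let $M$ be a von Neumann algebra with a faithful normal tracial state. The closed densely defined operators affiliated with $M$ form a $*$-algebra $\mathcal U(M)$. For convergence in measure, it is a complete metrizable topological algebra in which $M$ is dense [19]. We use three standard consequences.

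1. A positive element of $M$ with zero kernel is invertible in $\mathcal U(M)$.
2. The algebra $M$ is a factor if and only if $\mathcal U(M)$ has centre $\mathbb C$.
3. If a unital $*$-subalgebra $\mathcal A\subset M$ generates the von Neumann algebra $N$, then the closure of $\mathcal A$ in $\mathcal U(M)$ is $\mathcal U(N)$. This follows from Kaplansky's density theorem and the completeness of $\mathcal U(N)$.

**2.5. Theorem** (Ayupov and Kudaybergenov [1]). *Let $M$ and $N$ be of type $\mathrm{II}_1$. Every ring isomorphism $\Phi:\mathcal U(M)\to\mathcal U(N)$ has the form $\Phi(x)=a\Psi(x)a^{-1}$, where $a\in\mathcal U(N)$ is invertible and $\Psi$ extends a real linear $*$-isomorphism $M\to N$.*

If $\Phi$ is complex linear, then so is $\Psi$.

*2.6. Notation.* In Sections 4, 5 and 7 we fix $\varphi$ as in the Theorem and use it to identify the two algebras:
$$A=\mathbb CH=\mathbb C\Gamma.$$
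Thus $\Gamma$ and $H$ are subgroups of $A^\times$, and each is a basis of $A$. We write $\|x\|_1$ for the $\ell^1$-norm in the basis $H$. Since $A$ is a finitely generated algebra, $H$ is a finitely generated group.

# Part I. Representations with finite image

## 3. The Casimir operator

Fix an odd prime $p$, and let $\mathfrak g$ be the Lie algebra of $\mathbf G$ over $\mathbb Q_p$. The group $\Gamma$ is relatively compact in $\mathbf G(\mathbb Q_p)$. So every $g\in\Gamma$ has a logarithm $\log g=\frac1n\log(g^n)\in\mathfrak g$, for $n$ sufficiently divisible.

**3.1. Lemma.** *The elements $\log g$, for $g\in\Gamma$, span $\mathfrak g$.*

*Proof.* Their span $\mathfrak a$ is stable under $\Gamma$, so it is an ideal by Zariski density. Elements of $\Gamma$ close to $1$ satisfy $\operatorname{Ad}g=\exp(\operatorname{ad}\log g)$, so a subgroup of finite index acts trivially on $\mathfrak g/\mathfrak a$. Then $\mathbf G$ acts trivially on it too. As $\mathfrak g$ is semisimple, $\mathfrak a=\mathfrak g$. $\square$

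*3.2. Definition.* A *tame module* is a Banach space $W$ over $\mathbb Q_p$ on which $\Gamma$ acts by bounded operators, in such a way that every $g\in\Gamma$ has a power $g^n$, $n\ge1$, with $\|g^n-1\|\le1/p$. We then set
$$\log_Wg=\tfrac1n\log(g^n).$$
This is a bounded operator, independent of $n$.

Choose $g_1,\dots,g_r\in\Gamma$ whose logarithms $X_i$ form a basis of $\mathfrak g$. Write the Casimir element of the Killing form as $\sum c_{ij}X_iX_j$. The *Casimir operator* of $W$ is
$$\Omega_W=\sum_{i,j}c_{ij}\,(\log_Wg_i)(\log_Wg_j).$$
Every continuous equivariant linear map between tame modules commutes with $\Omega$.

**3.3. Proposition.** *Let $W$ be a finite dimensional $\mathbb Q_p\Gamma$-module. Then $W$ is tame and $\Omega_W$ commutes with $\Gamma$. Moreover, $\Omega_W=0$ if and only if $\Gamma$ has finite image in $\mathrm{GL}(W)$. This is always so when $\dim W=1$.*

*Proof.* Let $\rho$ be the representation, and let $\rho':\mathfrak g\to\operatorname{End}W$ be the derivative of $\tilde\rho$ in 2.2. For $n$ sufficiently divisible, $\rho(g^n)=\exp(n\rho'(\log g))$. Hence $W$ is tame and $\log_Wg=\rho'(\log g)$. So $\Omega_W$ is the image of the Casimir element under $\rho'$.

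Applying the last formula to $\gamma g\gamma^{-1}$ and using 3.1, we get
$$\rho(\gamma)\rho'(X)\rho(\gamma)^{-1}=\rho'(\operatorname{Ad}(\gamma)X)\qquad(\gamma\in\Gamma,\ X\in\mathfrak g).$$
The Casimir element is invariant under $\operatorname{Ad}\gamma$, so $\Omega_W$ commutes with $\rho(\gamma)$.

Over an algebraic closure, the Casimir element acts on every non-trivial simple $\mathfrak g$-module by a positive rational number. So $\Omega_W=0$ if and only if $\rho'=0$, that is, if and only if $\rho(\Gamma)$ is finite. In dimension one, $\rho'=0$ because $\mathfrak g$ is semisimple. $\square$

## 4. A $p$-adic quotient

So far $H$ is an arbitrary finitely generated group. We now give it a quotient on which one can differentiate.

**4.1. Lemma.** *The group $H$ has a finite dimensional complex representation with infinite image.*

*Proof.* The adjoint representation of $\Gamma$ on the rational Lie algebra of $\mathbf G$ preserves a lattice. If all eigenvalues of all elements had modulus at most one, its character would take finitely many values on $\Gamma$. It would then be constant on $\mathbf G$, which is false. So some $g\in\Gamma$ has an eigenvalue of modulus greater than one.

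In a large tensor power $V$ of the complexified adjoint representation, the spectral radius of $g$ exceeds $\|g\|_1$. Regard $V$ as an $A$-module. If $H$ had finite image, it would preserve a norm on $V$, and $g$ would have operator norm at most $\|g\|_1$. $\square$

**4.2. Proposition.** *There are a subring $R\subset\mathbb C$, an odd prime $p$, an embedding $R\subset\mathbb Z_p$, an infinite closed subgroup $K\subset\mathrm{GL}_d(\mathbb Z_p)$, and a homomorphism $H\to K$ with dense image, such that:*

1. *$RH=R\Gamma$ inside $A$;*
2. *no element of $K$ other than $1$ commutes with the Lie algebra of $K$.*

*Proof.* Let $\rho:H\to\mathrm{GL}_n(\mathbb C)$ be given by 4.1. Choose finite symmetric generating sets of $H$ and $\Gamma$. Let $R$ be generated by the coefficients of each generator in the other basis, and by the entries of $\rho$ on the generators of $H$. Then (1) holds. By Cassels' theorem [9], the finitely generated domain $R$ embeds in $\mathbb Z_p$ for infinitely many $p$. We choose an odd one.

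Let $K'$ be the closure of $\rho(H)$ in $\mathrm{GL}_n(\mathbb Z_p)$. It is an infinite compact $p$-adic Lie group, so its Lie algebra $\mathfrak k$ is non-zero. By (1) we have $\mathbb Q_pH=\mathbb Q_p\Gamma$, so all finite dimensional $\mathbb Q_pH$-modules are semisimple. By Clifford's theorem, the open normal subgroups of $K'$ act semisimply on $\mathbb Q_p^n$. Hence so does $\mathfrak k$, and $\mathfrak k$ is reductive.

If $\mathfrak k$ had a non-zero abelian quotient, some subgroup $H_1$ of finite index in $H$ would have a non-zero homomorphism to $\mathbb Q_p$. Shapiro's lemma would give $H^1(H,\mathbb Q_p[H/H_1])\ne0$, against semisimplicity. So $\mathfrak k$ is semisimple.

Put $K=\operatorname{Ad}(K')\subset\operatorname{Aut}(\mathfrak k)$, and use a basis of a $K$-stable lattice in $\mathfrak k$. The Lie algebra of $K$ is $\operatorname{ad}\mathfrak k$. Since $k\operatorname{ad}(Y)k^{-1}=\operatorname{ad}(kY)$ and $\operatorname{ad}$ is injective, (2) holds. $\square$

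*4.3. Notation.* Let $\bar H$ be the image of $H$ in $K$. It is infinite, and it is ICC: every non-trivial conjugacy class is infinite. Indeed, an element with finitely many conjugates centralizes an open subgroup of $K$, so it is trivial by (2).

For $j\ge1$, let $K_j$ be the kernel of reduction modulo $p^j$ on $K$, and let $Q_j=K/K_j$. The surjection $H\to Q_j$ gives a surjective algebra homomorphism
$$\pi_j:A\longrightarrow\mathbb CQ_j.$$

## 5. The support of the Casimir operator

**5.1. Theorem.** *For every $j\ge1$, the group $\pi_j(\Gamma)$ is finite.*

We shall prove that $\Omega$ vanishes on locally constant functions on $K$. To do so, we place them among the locally analytic functions, where they have primitives.

*5.2. Construction.* Let $X=M_d(\mathbb Z_p)$. Let $W_j$ be the space of functions $f:X\to\mathbb Q_p$ such that, for every $x_0\in X$, the function $y\mapsto f(x_0+p^jy)$ is a power series in the entries of $y$ whose coefficients tend to zero. The maximum of the absolute values of all these coefficients makes $W_j$ a Banach space. The inclusions $W_j\subset W_{j+1}$ are continuous, and the union $W$ is the space of locally analytic functions on $X$.

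The group $K$ acts on $W_j$ by left translations, $(kf)(x)=f(k^{-1}x)$, and also by right translations. Both actions are isometric and continuous. Through the left action, $W_j$ is a module over $\mathbb Z_pH=\mathbb Z_p\Gamma$.

An element of $K_{j+1}$ changes the coordinate $y$ only by a multiple of $p$. So $\Gamma$ acts on the unit ball of $W_j$ modulo $p$ through the units of the finite ring $\mathbb F_pQ_{j+1}$. Hence $W_j$ is tame. The operators $\Omega_{W_j}$ are compatible, and we define
$$z:W\to\mathbb Q_p,\qquad z(f)=(\Omega f)(1).$$
This linear form is continuous on each $W_j$.

**5.3. Lemma.** *The form $z$ is invariant under conjugation by $K$.*

*Proof.* Right translations are continuous and $\Gamma$-equivariant, so they commute with $\Omega$.

The functions that are polynomial of degree at most $n$ on each ball $x_0+p^jX$ form a finite dimensional $K$-stable subspace of $W_j$. On it, $\Omega$ commutes with $\Gamma$ by 3.3. Therefore it commutes with $H\subset\mathbb Z_p\Gamma$, and with $K$ by density. The union of these subspaces is dense in $W_j$, so $\Omega$ commutes with left translations as well.

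Finally, conjugation fixes the point $1\in X$. $\square$

**5.4. Lemma.** *Every $k\in K$ other than $1$ has a neighbourhood $U$ in $X$ such that $z(\mathbf 1_B)=0$ for all balls $B\subset U$.*

*Proof.* By 4.2(2), there is $Y$ in the Lie algebra of $K$ with $Yk-kY\ne0$. For $F\in W$, put
$$DF(x)=\frac{d}{dt}\Big|_{t=0}F(e^{tY}xe^{-tY}).$$
If $F\in W_j$, the difference quotients converge in $W_j$, by Taylor's formula. So $z(DF)=0$ by 5.3.

Choose a linear complement $\Sigma$ to $Yk-kY$ in $M_d(\mathbb Q_p)$. The analytic map
$$(t,y)\longmapsto e^{tY}(k+y)e^{-tY},\qquad t\in\mathbb Q_p,\ y\in\Sigma,$$
is defined near $(0,0)$ and has invertible derivative there. By the inverse function theorem, $t$ is an analytic function on a neighbourhood $U$ of $k$, and $Dt=1$.

For a ball $B\subset U$, the function $F=t\cdot\mathbf 1_B$ is locally analytic on $X$, because $B$ is open and closed. We have $DF=\mathbf 1_B$, so $z(\mathbf 1_B)=0$. $\square$

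Supports of invariant locally analytic distributions were studied by Kohlhaase [16]. We need only the elementary case above.

*5.5. Proof of Theorem 5.1.* Restriction of locally constant functions from $X$ to $K$ is surjective and equivariant, so it commutes with $\Omega$. Hence $z$ is well defined on the locally constant functions $f$ on $K$.

By compactness, $f-f(1)$ is the restriction of a linear combination of functions $\mathbf 1_B$ as in 5.4. So $z(f-f(1))=0$. The constants form a module of dimension one, which $\Omega$ kills by 3.3. Thus $(\Omega f)(1)=0$ for every such $f$. Applying this to the right translates of $f$ gives $\Omega f=0$.

In particular, $\Omega$ vanishes on the regular representation of $Q_j$ over $\mathbb Q_p$. By 3.3, the image of $\Gamma$ in $\mathbb Q_pQ_j$ is finite. This image lies in $RQ_j$, which is also a subring of $\mathbb CQ_j$, and there it equals $\pi_j(\Gamma)$. $\square$

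# Part II. Reconstruction

## 6. Comparing two unitary structures

A finite group of matrices is conjugate to a unitary group. The next proposition controls the conjugating matrix, independently of the dimension. As in the construction of dimension expanders by Lubotzky and Zelmanov [17], we apply property (T) to projections.

On $M_n(\mathbb C)$, we write $\operatorname{tr}$ for the normalized trace, $\|\cdot\|$ for the operator norm, and $\|x\|_2=\operatorname{tr}(x^*x)^{1/2}$.

**6.1. Proposition.** *Let $C\ge1$, and choose $s>0$ with $C^2e^{-2s}\le\kappa^2/8$. Let $\pi:\Gamma\to\mathrm{GL}_n(\mathbb C)$ be irreducible with finite image, and suppose that $\|\pi(g)\|\le C$ for $g\in S$. Then there is a positive invertible matrix $b$ such that $b\pi(g)b^{-1}$ is unitary for all $g\in\Gamma$, and*
$$\operatorname{tr}\mathbf 1_{\{|\log b|>\ell s\}}\ \le\ (1+\kappa^2/8)^{-\ell}\qquad\text{for all integers }\ell\ge0.$$

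*Proof.* Let $b$ be the positive square root of $\sum_{x\in\pi(\Gamma)}x^*x$. Then $u_g=b\pi(g)b^{-1}$ is unitary. Rescale $b$ so that $1$ is a median of its eigenvalues.

Let $\Gamma$ act on $(M_n(\mathbb C),\|\cdot\|_2)$ by conjugation by $u_g$. The invariant vectors are the scalars. For a projection $E$ of trace $\mu\le1/2$, the squared distance to the scalars is $\mu(1-\mu)\ge\mu/2$. Also
$$\|u_gEu_g^*-E\|_2^2=2\|(1-E)u_gE\|_2^2=2\|Eu_g(1-E)\|_2^2.$$
By 2.1, there is therefore $g\in S$ such that
$$\|(1-E)u_gE\|_2^2=\|Eu_g(1-E)\|_2^2\ \ge\ \kappa^2\mu/4.\tag{$*$}$$

Let $E_t=\mathbf 1_{\{\log b>t\}}$ and $\mu(t)=\operatorname{tr}E_t$. For $g\in S$ we have
$$\|(1-E_{t-s})u_gE_t\|\le\|(1-E_{t-s})b\|\cdot\|\pi(g)\|\cdot\|b^{-1}E_t\|\le Ce^{-s}.$$
Splitting $1-E_t$ into the orthogonal projections $1-E_{t-s}$ and $E_{t-s}-E_t$, we obtain
$$\|(1-E_t)u_gE_t\|_2^2\ \le\ C^2e^{-2s}\mu(t)+\mu(t-s)-\mu(t).$$
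For $t\ge0$ we have $\mu(t)\le1/2$, so $(*)$ gives $\mu(t-s)\ge(1+\kappa^2/8)\mu(t)$. Hence $\mu(\ell s)\le\frac12(1+\kappa^2/8)^{-\ell}$.

For the lower tail, put $F_t=\mathbf 1_{\{\log b<-t\}}$. Then
$$\|F_tu_g(1-F_{t-s})\|\le\|F_tb\|\cdot C\cdot\|b^{-1}(1-F_{t-s})\|\le Ce^{-s}.$$
The second expression in $(*)$ now gives the same bound for $\operatorname{tr}F_{\ell s}$. $\square$

## 7. The main result

**7.1. Theorem.** *Let $\Gamma$ be a higher rank lattice, $H$ a group, and $\varphi:\mathbb CH\to\mathbb C\Gamma$ an isomorphism of $\mathbb C$-algebras. Then $\varphi$ extends to an isomorphism of topological algebras $\mathcal U(LH)\to\mathcal U(L\Gamma)$. There are a $*$-isomorphism $\Psi:LH\to L\Gamma$ and an invertible $a\in\mathcal U(L\Gamma)$ such that $\varphi(x)=a\Psi(x)a^{-1}$ for all $x\in\mathbb CH$.*

*Proof.* We use the notation of 2.6 and 4.3. Give $B_j=\mathbb CQ_j$ its usual involution and its usual tracial state $\tau_j$. Since $\pi_j(H)$ consists of unitaries, $\|\pi_j(x)\|\le\|x\|_1$ for all $x\in A$.

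The algebra $B_j$ is a product of matrix algebras. In each of them, $\Gamma$ acts irreducibly because $\pi_j$ is onto, and it has finite image by 5.1. Apply 6.1 to each factor, with $C=\max(1,\max_{g\in S}\|g\|_1)$. As $\tau_j$ is a convex combination of the normalized traces, we obtain positive invertible elements $b_j\in B_j$ with the following two properties:

- the homomorphism $u_j=b_j\pi_j(\cdot)b_j^{-1}$ sends $\Gamma$ to unitaries;
- $\tau_j\big(\mathbf 1_{\{|\log b_j|>t\}}\big)\to0$ as $t\to\infty$, uniformly in $j$.

Let $(M,\tau)$ be the tracial ultraproduct of the $(B_j,\tau_j)$ along a free ultrafilter. For $x\in A$, the sequences $\pi_j(x)$ and $u_j(x)$ are bounded. They define algebra homomorphisms
$$\pi,\,u:A\longrightarrow M,$$
where $\pi$ is unitary on $H$ and $u$ is unitary on $\Gamma$.

The sequence $c_j=(1+b_j)^{-1}$ defines an element $c\in M$ with $0\le c\le1$. By the uniform tail estimate, the spectral measure of $c$ has no atom at $0$ or $1$. So $c$ and $1-c$ are invertible in $\mathcal U(M)$, and so is $b=(1-c)c^{-1}$. The identities
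$$c_j\,u_j(x)\,(1-c_j)=(1-c_j)\,\pi_j(x)\,c_j$$
involve only bounded sequences, so they pass to $M$. They give
$$u(x)=b\,\pi(x)\,b^{-1}\qquad(x\in A).\tag{$**$}$$

The groups $K_j$ decrease to $1$. So $\tau(\pi(h))$ equals $1$ if $h\in H$ has trivial image in $\bar H$, and $0$ otherwise. Thus the $*$-algebra $\pi(A)$ generates a copy of $L\bar H$. Let $N$ be the von Neumann algebra generated by the $*$-algebra $u(A)$. Conjugation by $b$ is a homeomorphism of $\mathcal U(M)$. Taking closures in $(**)$ and using 2.4(3), we find
$$\mathcal U(N)=b\;\mathcal U(L\bar H)\;b^{-1}.$$

Since $\bar H$ is infinite and ICC, $L\bar H$ is a $\mathrm{II}_1$ factor. By 2.4(2), $N$ is a factor, and it is infinite dimensional. Theorem 2.3 now shows that $u$ identifies $L\Gamma$ with $N$. In particular, $u$ is injective on $A$. By $(**)$ so is $\pi$, and therefore $H=\bar H$.

Thus conjugation by $b$ is an isomorphism of topological algebras $\mathcal U(LH)\to\mathcal U(L\Gamma)$, and $(**)$ says that it extends $\varphi$. The last assertion follows from 2.5. $\square$

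**7.2. Corollary.** *In this situation $\varphi$ preserves the canonical traces, and $H$ is a linear ICC group with property (T).*

*Proof.* The elements $u_j(x)$ and $\pi_j(x)$ are conjugate in $B_j$, so $\tau\circ u=\tau\circ\pi$. These are the two canonical traces. The group $H=\bar H$ is linear and ICC by 4.3. For ICC groups, property (T) depends only on the von Neumann algebra [10]. $\square$

*7.3. Definition.* A group $\Gamma$ is *$W^*$-superrigid* if every countable group $H$ with $LH\cong L\Gamma$ is isomorphic to $\Gamma$.

**7.4. Corollary.** *Let $\Gamma$ be a $W^*$-superrigid higher rank lattice, and let $k$ be a field of characteristic zero. If $H$ is a group with $kH\cong k\Gamma$ as $k$-algebras, then $H\cong\Gamma$.*

*Proof.* Both groups are finitely generated, so the isomorphism is defined over a finitely generated subfield of $k$. Embed this subfield in $\mathbb C$ and apply 7.1. $\square$

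## 8. Congruence subgroups

This section uses no operator algebras. Fix $n\ge3$ and $m\ge3$, and let $\Gamma=\Gamma(m)$ be the kernel of $\mathrm{SL}_n(\mathbb Z)\to\mathrm{SL}_n(\mathbb Z/m)$. It is torsion-free.

**8.1. Theorem.** *If $H$ is a group with $\mathbb ZH\cong\mathbb Z\Gamma(m)$, then $H\cong\Gamma(m)$.*

We quote three facts.

- (a) Every subgroup of finite index in $\mathrm{SL}_n(\mathbb Z)$ contains some $\Gamma(l)$, and $\Gamma(l)$ is the normal closure of $1+lE_{13}$ in $\mathrm{SL}_n(\mathbb Z)$ [3].
- (b) The group $\Gamma$ has a finite classifying space, and $\mathrm{GL}_r(\mathbb Z)$ has virtual cohomological dimension $r(r-1)/2$ [6].
- (c) A discrete Zariski dense subgroup of $\mathrm{SL}_n(\mathbb R)$ that contains a lattice of the unipotent radical of a proper parabolic subgroup is a lattice (Benoist and Miquel [5], completing work of Oh and others).

Let $\varphi:\mathbb ZH\to\mathbb Z\Gamma$ be an isomorphism. After twisting by a character $H\to\{\pm1\}$, it preserves augmentations. Let $I$ be the augmentation ideal of $\mathbb Z\Gamma$.

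We start with Sandling's device for unit groups of rings [21]. The standard representation $\rho:\mathbb Z\Gamma\to M_n(\mathbb Z)$ sends $I$ into $mM_n(\mathbb Z)$. So for $h\in H$, the matrix $\rho\varphi(h)$ is invertible and congruent to $1$ modulo $m$. As $m\ge3$, its determinant is $1$. We get a homomorphism
$$i=\rho\varphi:H\longrightarrow\Gamma,$$
and we shall prove that it is bijective. Fix a prime $p$ dividing $m$, and denote pro-$p$ completions by a subscript $p$.

**8.2. Lemma.** *The map $i$ induces an isomorphism $H_p\to\Gamma_p$. It is injective and has Zariski dense image.*

*Proof.* The commutator subgroup of $\Gamma$ is normal in $\mathrm{SL}_n(\mathbb Z)$, contains $1+m^2E_{13}$, and lies in $\Gamma(m^2)$. By (a), it equals $\Gamma(m^2)$. So $\rho$ induces an injection
$$\Gamma^{ab}=I/I^2\longrightarrow mM_n(\mathbb Z)/m^2M_n(\mathbb Z).$$
It follows that $i$ and $\varphi$ induce the same map $H^{ab}\to\Gamma^{ab}$, which is therefore bijective. Hence $H_p\to\Gamma_p$ is onto.

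The ring $\mathbb Z_p[[\Gamma_p]]$ is the $(p,I)$-adic completion of $\mathbb Z\Gamma$, and likewise for $H$. Thus $\varphi$ induces an isomorphism $\mathbb Z_p[[H_p]]\to\mathbb Z_p[[\Gamma_p]]$, while $i$ induces a surjection. The quotients by corresponding powers of the maximal ideals are finite of the same order, so this surjection is bijective.

As $\Gamma$ is residually $p$, the ring $\mathbb Z\Gamma$ embeds in its completion. So $H$ embeds in $H_p$, and $i$ is injective. Finally, $i(H)$ has open closure in $\mathrm{SL}_n(\mathbb Z_p)$, so it is Zariski dense. $\square$

**8.3. Lemma.** *The subgroup $i(H)$ has finite index in $\Gamma$.*

*Proof.* Put $\nu=n(n-1)/2$. Let $U\subset\Gamma$ be the subgroup of upper unitriangular matrices. The $\nu$ functions $g\mapsto g_{rs}/m \bmod p$, for $r<s$, are homomorphisms $\Gamma\to\mathbb F_p$. We claim that their cup product is non-zero on $U$.

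Indeed, ordering the positions by $s-r$ gives a central series of $U$ with infinite cyclic quotients. Each homomorphism is non-zero on its own term of the series and zero on the next one. The claim follows by induction from the Gysin sequences. Consequently $H_\nu(\Delta,\mathbb F_p)\ne0$ for every group $\Delta$ between $U$ and $\Gamma$.

For any group $G$, Hochschild homology decomposes over the conjugacy classes [8]:
$$HH_\nu(\mathbb F_pG)=\bigoplus_{[g]}H_\nu(C_G(g),\mathbb F_p).$$
The elements $1+kmE_{1n}$, for $k\ge1$, centralize $U$ and are pairwise non-conjugate. So $HH_\nu(\mathbb F_p\Gamma)$ is infinite dimensional, and hence so is $HH_\nu(\mathbb F_pH)$. The summand $H_\nu(H,\mathbb F_p)\cong H_\nu(\Gamma,\mathbb F_p)$ is finite dimensional by (b). Therefore some $h\ne1$ in $i(H)$ has a centralizer $\Delta\subset i(H)$ of cohomological dimension at least $\nu$. The matrix $h$ is not scalar.

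Suppose that $E=\mathbb Q[h]$ is a field, and put $r=n/[E:\mathbb Q]$. Then $r\le n-2$. The torsion-free group $\Delta$ is discrete in $\mathrm{GL}_r(E\otimes\mathbb R)\cap\mathrm{SL}_n(\mathbb R)$. The quotient of this Lie group by a maximal compact subgroup is contractible, of dimension at most $n(r+1)/2-1<\nu$. This is impossible.

So the minimal polynomial of $h$ has a proper factor $f$, and $\Delta$ preserves the rational subspace $\ker f(h)$, of some dimension $0<r<n$. Let $V$ be the unipotent radical of the stabilizer of this subspace. By (b),
$$\nu\ \le\ \operatorname{rank}(\Delta\cap V)+\binom r2+\binom{n-r}2=\operatorname{rank}(\Delta\cap V)+\nu-r(n-r).$$
Thus $\Delta\cap V$ is a lattice in $V\cong\mathbb R^{r(n-r)}$. By 8.2 and (c), $i(H)$ is a lattice in $\mathrm{SL}_n(\mathbb R)$. $\square$

**8.4. Lemma.** *For every prime $\ell$, the groups $i(H)$ and $\Gamma$ have the same closure $G_\ell$ in $\mathrm{SL}_n(\mathbb Z_\ell)$.*

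*Proof.* Consider the irreducible continuous representations of $\Gamma_p$ over $\overline{\mathbb Q}_p$ of dimension at most $D$. By 2.2, each restricts to $\Gamma$ as the tensor product of an algebraic representation and a representation with finite image. There are finitely many of either kind in each dimension, the second kind by property (T). All of them can be written over the integers of a number field. So if $J_D\subset\mathbb Z\Gamma$ is their common annihilator, then $\Lambda=\mathbb Z\Gamma/J_D$ is an order in a semisimple $\mathbb Q$-algebra.

Both $i$ and $\varphi$ extend to isomorphisms of completed group rings. Hence $i^{-1}(J_D)$ and $\varphi^{-1}(J_D)$ both equal the ideal of $\mathbb ZH$ defined in the same way from $H_p$. So $i\varphi^{-1}$ induces an injective ring endomorphism of $\Lambda$. It extends to an automorphism of $\Lambda\otimes\mathbb Q$, which preserves the trace form. Its image therefore has the same discriminant as $\Lambda$, and equals $\Lambda$. In other words,
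$$\mathbb Z\Gamma=\mathbb Z[i(H)]+J_D\qquad\text{for every }D.$$

Suppose that some residue class of matrices modulo $\ell^k$ meets $\Gamma$ but not $i(H)$. Its indicator function is congruent modulo $\ell$ to an integer-valued polynomial $P$ on $M_n(\mathbb Z)$, made of binomial coefficients in the entries. On $\Gamma$, the function $P$ is a matrix coefficient of an algebraic representation. Such representations extend to $\Gamma_p$, because $p$ divides $m$. So the linear extension of $P$ to $\mathbb Z\Gamma$ kills $J_D$ for large $D$. It vanishes modulo $\ell$ on $i(H)$, hence on all of $\mathbb Z\Gamma$. This is a contradiction. $\square$

*8.5. Proof of Theorem 8.1.* If $\ell$ divides $m$, then $G_\ell$ is a pro-$\ell$ group. Otherwise $G_\ell=\mathrm{SL}_n(\mathbb Z_\ell)$, whose only finite simple quotient is $\mathrm{PSL}_n(\mathbb F_\ell)$. So no two of the $G_\ell$ have a common finite simple quotient. By 8.4 and Goursat's lemma, $i(H)$ is dense in $\prod_\ell G_\ell$. By 8.3 and (a), it contains a principal congruence subgroup. Hence $i(H)=\Gamma$, and $i$ is an isomorphism by 8.2. $\square$

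## 9. Comments

*9.1. Example.* The operator $a$ cannot be omitted from Theorem 7.1. Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$, and let $\sigma\in\Gamma$ have order two. Then $x=2+\sigma$ is a unit of $\mathbb C\Gamma$. As $x^*x=5+4\sigma$ is not central, conjugation by $x$ does not respect the involution.

*9.2. Remark.* Theorem 7.1 does not use the congruence subgroup property. The logarithms in 3.2 ignore all finite quotients of $\Gamma$, whether or not they are congruence quotients. This is why cocompact lattices need no separate treatment.

*9.3. Remark.* Our estimates on $a$ are in measure only. We do not know whether it can always be chosen bounded, or even in $\mathbb C\Gamma$. Nor have we treated lattices in $\mathrm{Sp}(n,1)$, $n\ge2$. They have property (T) and are superrigid, but the analogue of Theorem 2.3 fails for them.
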